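\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\wei}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Optimal transport and mean oscillation]{$W^{1,p}$ estimates for optimal transport maps between densities of small mean oscillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide whether Caffarelli's interior $W^{1,p}$ theory for optimal transport maps extends from continuous densities to densities of vanishing mean oscillation. It does in the plane, and it does not in any higher dimension. In dimensions $n\ge3$ we also find the critical modulus of mean oscillation. The map is in $W^{1,p}_{\rm loc}$ for every finite $p$ when the modulus is $o(1/|\log r|)$, while a counterexample has modulus $O(1/|\log r|)$. Oscillation is measured relative to the local size of each density. This also yields partial $W^{1,p}$ regularity on arbitrary domains, for densities which may be discontinuous, degenerate or unbounded.
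\end{abstract}

\maketitle

\section{Introduction}

This paper studies the Sobolev regularity of the optimal map for the quadratic cost. Let $\Omega,\Omega^*\subset\R^n$, $n\ge2$, be bounded open sets. Let $f$ and $g$ be integrable densities of equal mass, positive a.e.\ in $\Omega$ and $\Omega^*$ respectively, and zero elsewhere. By \cite{Br}, the optimal map is the gradient of a convex function $u:\R^n\to\R$, which solves
\begin{equation}\label{main}
\det D^2u=\frac{f}{g(\nabla u)}\quad\text{a.e. in }\Omega,\qquad (\nabla u)_\#(f\,dx)=g\,dy .
\end{equation}
We ask how much mean oscillation $f$ and $g$ may have if $D^2u$ is to be locally $p$-integrable for large $p$.

Suppose first that $\Omega^*$ is convex and that
\begin{equation}\label{bounds}
\Lambda^{-1}\le f\le\Lambda\ \text{ in }\Omega,\qquad \Lambda^{-1}\le g\le\Lambda\ \text{ in }\Omega^* .
\end{equation}
Caffarelli \cite{Ca1,Ca2} proved that $u\in C^{1,\alpha}_{\rm loc}$ for some $\alpha>0$, and that $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$ if the densities are continuous. Under \eqref{bounds} alone one has $u\in W^{2,1+\varepsilon}_{\rm loc}$ \cite{DF1,DFS,Sc}. Wang's examples \cite{Wa} show that $\varepsilon$ may be small, and the sharp planar exponent is studied in \cite{LYYZ}. Without convexity, regularity holds off a closed null set; see \cite{FK} for bounded densities and \cite{DF2,Go} for continuous ones.

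In the linear theory, continuity of the coefficients can be relaxed to vanishing mean oscillation (VMO) \cite{CFL,CP}. The closest result for the Monge--Amp\`ere equation is due to Huang \cite{Hu}, who obtained $W^{2,p}$ estimates when the right-hand side is bounded between positive constants and has small mean oscillation over the \emph{sections of the solution}; see also \cite{TZ}. That hypothesis involves the unknown $u$. Sections can be very thin, and a VMO function can oscillate by a fixed amount on thin sets. To our knowledge, it has remained open whether Caffarelli's theorem for \eqref{main} holds when $f$ and $g$ belong to the ordinary space VMO.

We show that the answer is yes for $n=2$ and no for $n\ge3$, and we identify the modulus which replaces VMO in higher dimensions. The method for the positive results comes from the work of Cao, Mengesha and Phan \cite{CMP} on linear equations that degenerate like a weight. Their idea is to measure mean oscillation relative to the weight, as in \cite{MW}. The hypothesis then survives division by the local average of the weight, so that one can normalize at each scale, approximate by compactness, and run the level set argument of Caffarelli and Peral \cite{CP}. We apply this to the two weights $f$ and $g$, normalized separately on dual ellipsoids. In the plane we measure the error against a third weight, $\Delta u$.

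The dependence on the dimension has a simple explanation. On a thin section, a VMO density is almost independent of the shortest direction. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of the Hessian at a given scale. Then $f$ is almost constant in the direction of $\lambda_n$, and $g$ is almost constant in the direction of $\lambda_1$. In the plane each density is left with one variable, and this limiting problem has bounded second derivatives. In $\R^3$, $f$ can lower $\lambda_1$ while raising $\lambda_2$, and $g$ can then lower $\lambda_2$ while raising $\lambda_3$. Repeating the two moves produces a singularity.

Section \ref{sec-main} states the theorems and constructs the counterexample. Section \ref{sec-prelim} collects facts on weights, sections and coverings. The estimates in general dimension are proved in Section \ref{sec-all}, and the planar estimates in Section \ref{sec-plane}. The appendix builds the basic block of the counterexample.

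\section{Statements of main results and examples}\label{sec-main}

\subsection{Main results}
We write $\wei{f}_E=\fint_Ef\,dx$, $B_r=B_r(0)$ and $q(x)=|x|^2/2$. For matrices, $|\cdot|$ is the operator norm.

\begin{definition}
For a weight $f$ on $\Omega$ and a set $E$ with $\int_Ef>0$, let
\[
\osc(f,E)=\frac{1}{\int_Ef}\int_E|f-\wei f_E|\,dx .
\]
Let $\omega_f(r)$ be the supremum of $\osc(f,B)$ over all balls $B\subset\Omega$ of radius at most $r$. We say that $f\in\W(\Omega)$ if $f=f_1f_2$, where $f_1$ is positive and continuous in $\Omega$ and $\omega_{f_2}(r)|\log r|\to0$ as $r\to0$.
\end{definition}

By the Cauchy--Schwarz inequality, $\osc(f,B)^2\le(\int_Bf)^{-1}\int_B|f-\wei f_B|^2f^{-1}$. The right-hand side is the oscillation used in \cite{CMP}, applied to the weight itself. Under \eqref{bounds}, the condition $\omega_f(0+)=0$ says that $f\in{\rm VMO}$.

Our first theorem holds in every dimension. Its first part requires no bounds on the densities.

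\begin{theorem}\label{thm-all}
Let $n\ge2$, $f\in\W(\Omega)$ and $g\in\W(\Omega^*)$.
\begin{itemize}
\item[(i)] There is an open set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|=0$ such that $u\in W^{2,p}_{\rm loc}(\Omega_0)$ for all $p<\infty$.
\item[(ii)] If $\Omega^*$ is convex and \eqref{bounds} holds, then one can take $\Omega_0=\Omega$.
\end{itemize}
\end{theorem}

In the plane no rate is needed.

\begin{theorem}\label{thm-plane}
Let $n=2$, let $\Omega^*$ be convex, and assume \eqref{bounds}. For each $p\in(1,\infty)$ there is $\delta=\delta(p,\Lambda)>0$ such that $u\in W^{2,p}_{\rm loc}(\Omega)$ whenever $\omega_f(r_0)+\omega_g(r_0)\le\delta$ for some $r_0>0$. In particular, if $f,g\in{\rm VMO}$, then $u\in W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$.
\end{theorem}

The last theorem shows that Theorem \ref{thm-plane} fails for $n\ge3$, and that $o(1/|\log r|)$ cannot be replaced by $O(1/|\log r|)$ in Theorem \ref{thm-all}(ii).

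\begin{theorem}\label{thm-counter}
Let $n\ge3$ and $\Lambda>1$. There is $\alpha=\alpha(\Lambda)\in(0,1)$ with the following property. For every $\delta>0$ there are bounded convex open sets $\Omega,\Omega^*$, densities satisfying \eqref{bounds}, and a constant $C$ such that
\[
\omega_f(r)+\omega_g(r)\le\min\Big\{\delta,\frac{C}{|\log r|}\Big\}\quad\text{for }0<r<\tfrac12,
\]
but $u\notin C^{1,\alpha}_{\rm loc}(\Omega)$. Hence $u\notin W^{2,p}_{\rm loc}(\Omega)$ for $p\ge n/(1-\alpha)$.
\end{theorem}

\begin{remark}
The class $\W$ contains all positive continuous functions, so Theorem \ref{thm-all} contains Caffarelli's theorem. For bounded densities, part (ii) is close to \cite{Hu} once Lemma \ref{ellipsoid} below is known. Part (i) admits unbounded and degenerate densities, which are not covered by \cite{DF2,Go,Hu}. Theorem \ref{thm-plane} applies in a regime where the oscillation over sections is not controlled. All our estimates are interior ones, and for densities violating \eqref{bounds} we claim only partial regularity.
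\end{remark}

\subsection{A counterexample and examples}
\noindent{\bf (i) The counterexample.} We use the following block, which is constructed in the appendix. Points of $\R^3$ are written as $x=(x',x_3)$.

\begin{lemma}\label{block}
There are absolute constants $m\ge2$, $C_1$, $c>0$ and $\kappa_0\in(0,1)$ such that, for $0<\kappa\le\kappa_0$ and all large integers $N$, there is a smooth function $W=W_N$ on $\R^3$ with $D^2W>0$ and the following properties.
\begin{itemize}
\item[(a)] $W=q$ for $|x|\ge e^{mN}$, and $W=\frac12(e^{-\kappa N}x_1^2+e^{\kappa N}x_2^2+x_3^2)$ for $|x|\le e^{-mN}$.
\item[(b)] $G:=\log\det D^2W$ satisfies $[G]_{C^{1/2}}\le e^{mN}$ and $|G(x)-\chi(x_3)\phi(x')|\le C_1e^{-cN}$.
\item[(c)] Here $|\phi|\le C_1\kappa$ and $|\nabla\phi|\le e^{mN}$. Also $0\le\chi\le1$, $\chi(t)=0$ for $|t|\ge e^{mN}$, and $\|\chi\|_{{\rm BMO}(\R)}\le C_1/N$.
\end{itemize}
\end{lemma}

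The function $G$ acquires small mean oscillation once the third variable is compressed.

\begin{lemma}\label{compress}
If $0<l_3\le e^{-3mN}\min\{l_1,l_2\}$, then $G(x_1/l_1,x_2/l_2,x_3/l_3)$ has ${\rm BMO}(\R^3)$ norm at most $C/N$.
\end{lemma}

\begin{proof}
By (b), it suffices to consider $\chi(x_3/l_3)\phi(x_1/l_1,x_2/l_2)$. This function is supported in the slab $|x_3|\le\ell:=e^{mN}l_3$. On a cube of side at least $e^N\ell$, the average of its absolute value is at most $Ce^{-N}$. On a smaller cube, the factor $\phi$ varies by at most $Ce^{mN}e^N\ell/\min\{l_1,l_2\}\le Ce^{-N}$, and the factor $\chi$ has mean oscillation at most $C_1/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-counter}]
It is enough to treat $n=3$. For $n>3$ one adds $\frac12\sum_{i>3}x_i^2$ to $u$ and multiplies both domains by a cube.

\emph{The potential.} Fix $\kappa\le\kappa_0$ with $2C_1\kappa\le\log\Lambda$. For a large number $L_0$ and $t_0=1/2$, define
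\[
N_k=\Big\lfloor\frac{L_k}{6m}\Big\rfloor,\qquad L_{k+1}=L_k+\kappa N_k,\qquad t_k'=t_ke^{-3mN_k},\qquad t_{k+1}=t_ke^{-6mN_k}.
\]
Then $L_k$ grows geometrically, and
\begin{equation}\label{tk}
t_k=t_0\exp\big(-6m(L_k-L_0)/\kappa\big).
\end{equation}
Consider the matrices of determinant one
\[
H_k=\diag(e^{-L_k},1,e^{L_k}),\qquad H_k'=\diag(e^{-L_{k+1}},e^{\kappa N_k},e^{L_k}),
\]
and the ellipsoids $\E_k=\{|H_k^{1/2}x|<t_k\}$ and $\E_k'=\{|(H_k')^{1/2}x|<t_k'\}$. Put $r_k=t_ke^{-mN_k}$ and $r_k'=t_k'e^{-mN_k}$. Let $V_k(y)=W_{N_k}(y_3,y_2,y_1)$, and let $V_k^*$ be its Legendre transform. By Lemma \ref{block}(a), $V_k^*=q$ for $|x|\ge e^{mN_k}$, and
\[
V_k^*=\tfrac12(x_1^2+e^{-\kappa N_k}x_2^2+e^{\kappa N_k}x_3^2)\quad\text{for }|x|\le e^{-(m+1)N_k}.
\]
Set $u(0)=0$, $u=\frac12\wei{H_0x,x}$ outside $\E_0$, and
\[
u(x)=\begin{cases}
r_k^2\,W_{N_k}\big(H_k^{1/2}x/r_k\big)&\text{in }\E_k\setminus\E_k',\\[2pt]
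(r_k')^2\,V_k^*\big((H_k')^{1/2}x/r_k'\big)&\text{in }\E_k'\setminus\E_{k+1}.
\end{cases}
\]
The first expression equals $\frac12\wei{H_kx,x}$ outside $\E_k$ and $\frac12\wei{H_k'x,x}$ in $\E_k'$. The second equals $\frac12\wei{H_k'x,x}$ outside $\E_k'$ and $\frac12\wei{H_{k+1}x,x}$ in $\E_{k+1}$; here we use $2m+2\le3m$. Thus $u$ is a limit of smooth convex functions, and it is smooth with $D^2u>0$ away from the origin. By \eqref{tk}, both $\E_k$ and $\nabla u(\E_k)=H_k\E_k$ shrink to the origin. So $\nabla u$ is a homeomorphism and $\nabla u(0)=0$.

\emph{The densities.} Let $\Omega=H_0^{-1/2}B_1$ and $\Omega^*=H_0^{1/2}B_1$. On these sets put $\log f=\sum_kG_k$ and $\log g=\sum_kG_k^*$, where
\[
G_k(x)=\log\det D^2W_{N_k}\big(H_k^{1/2}x/r_k\big),\qquad G_k^*(y)=\log\det D^2V_k\big((H_k')^{-1/2}y/r_k'\big).
\]
The function $G_k$ vanishes outside $\E_k\setminus\E_k'$, and there $\det D^2u=e^{G_k}$. The function $G_k^*$ vanishes outside $\nabla u(\E_k'\setminus\E_{k+1})$, and in $\E_k'\setminus\E_{k+1}$ we have $\det D^2u=e^{-G_k^*(\nabla u)}$. Therefore \eqref{main} holds. The shells are disjoint, so \eqref{bounds} holds when $L_0$ is large.

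In $G_k$, the variable $x_3$ is compressed by a factor at most $e^{-L_k/2}\le e^{-3mN_k}$ relative to the other two variables. The same is true of $y_1$ in $G_k^*$. Lemma \ref{compress} gives
\[
\|G_k\|_{\rm BMO}+\|G_k^*\|_{\rm BMO}\le C/L_k .
\]
Summing in $k$, we get $\omega_f+\omega_g\le C/L_0\le\delta$ for large $L_0$.

By Lemma \ref{block}(b) and \eqref{tk}, the $C^{1/2}$ seminorms of $G_k$ and $G_k^*$ are at most $e^{C_2L_k}$ for some $C_2=C_2(\kappa)$. Take a ball of radius $r<1/2$. The terms with $4C_2L_k\le|\log r|$ contribute at most $Cr^{1/4}$ to the mean oscillation on it. The other terms contribute at most $C/|\log r|$, by the BMO bound and the geometric growth of $L_k$. This proves the required modulus.

\emph{The singularity.} At the point $z_k=(0,0,t_ke^{-L_k/2})\in\partial\E_k$ we have $\nabla u(z_k)=e^{L_k}z_k$. By \eqref{tk}, $|\nabla u(z_k)|$ is a constant multiple of $|z_k|^{1-\beta}$, where $\beta=(6m/\kappa+1/2)^{-1}$. The theorem follows with $\alpha=1-\beta/2$.
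\end{proof}

\noindent{\bf (ii) Admissible densities.} On a small ball about the origin, consider
\[
\log\log\tfrac1{|x|},\qquad \big(\log\log\tfrac1{|x|}\big)^{-1},\qquad 2+\sin\big(\log\log\log\tfrac1{|x|}\big).
\]
Each is $\exp\Psi(\log(1/|x|))$ with $|\Psi'(t)|\le C/(t\log t)$, and so has modulus $O(1/(|\log r|\log|\log r|))$. These members of $\W$ are respectively unbounded, degenerate, and bounded but discontinuous.

\section{Preliminaries on weights and sections}\label{sec-prelim}

We first pass from balls to ellipsoids of polynomial eccentricity.

\begin{lemma}\label{ellipsoid}
Let $f\in\W(\Omega)$, $m\ge1$ and $\Omega'\Subset\Omega$. Then $\osc(f,E)\to0$ as $s\to0$, uniformly over ellipsoids $E$ centered in $\Omega'$ with semi-axes in $[s^m,s]$.
\end{lemma}

\begin{proof}
The continuous factor varies by a ratio $1+o(1)$ on $E$, so we may assume $f=f_2$. If $B'\subset B$ are balls whose radii have ratio at least $1/2$, then
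\[
|\wei f_{B'}/\wei f_B-1|\le2^n\osc(f,B).
\]
Let $x_0$ be the center of $E$, $t=s^m$ and $\mu=\wei f_{B_{4s}(x_0)}$. Let $2E$ be the double of $E$ about $x_0$. For $z\in2E$, we can pass from $B_{4s}(x_0)$ to $B_t(z)$ in $O(m|\log s|)$ steps of the above kind. As $\omega_f(4s)|\log s|\to0$, we obtain $\wei f_{B_t(z)}=(1+o(1))\mu$. Hence $\fint_{B_t(z)}|f/\mu-1|=o(1)$. Since $B_t(x)\subset2E$ for $x\in E$, Fubini's theorem gives
\[
\int_E|f/\mu-1|\le\int_{2E}\fint_{B_t(z)}|f/\mu-1|\,dx\,dz=o(|E|).\qedhere
\]
\end{proof}

Next we recall known results; a general reference is \cite{Fi}. Call $(u,f,g)$ a \emph{triple} if $u$ is convex on $\R^n$, $f,g\ge0$ are integrable, and $(\nabla u)_\#(f\,dx)=g\,dy$. For every triple,
\begin{equation}\label{mass}
\int_{\partial u(E)}g=\int_Ef\quad\text{for Borel sets }E,\qquad f=g(\nabla u)\det D^2u\quad f\text{-a.e.}
\end{equation}
The first identity holds because $u^*$ is differentiable almost everywhere. The second is McCann's Jacobian equation \cite{Mc}, where $D^2u$ is the Aleksandrov Hessian.

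\begin{lemma}[{\cite[Chapter 3]{Fi}}]\label{pogorelov}
Let $S$ be convex with $B_r\subset S\subset B_R$. Let $w$ be an Aleksandrov solution of $\det D^2w=c$ in $S$, where $c>0$ is constant, with affine boundary values. Then $w$ is smooth and $D^2w>0$ in $S$. On $B_{r/2}$, the derivatives of $w$ of order at least two are bounded in terms of $n,r,R$, the order, and positive upper and lower bounds for $c$.
\end{lemma}

The sections of a differentiable convex function are the sets
\[
S(x,h)=\{z:u(z)<u(x)+\nabla u(x)\cdot(z-x)+h\}.
\]
By convexity, for $t\ge1$ the section $S(x,th)$ lies in the dilate of $S(x,h)$ by $t$ about $x$.

\begin{lemma}[{\cite{Ca1,Ca2,DFS}, \cite[Chapter 4]{Fi}}]\label{sections}
Assume \eqref{bounds} and let $\Omega^*$ be convex. Then $u$ is a strictly convex $C^1$ Aleksandrov solution of \eqref{main} in $\Omega$, and $\nabla u(\Omega)\subset\Omega^*$. It is smooth in $\Omega$ if $f,g$ are smooth. There are $K\ge2$ and $\gamma\in(0,1/2)$, depending only on $n,\Lambda$, with the following property. Each point of $\Omega$ is the center of a ball $U$, with associated constants $h_0,C_0$, such that for $x,z\in U$ and $h\le h_0$:
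\begin{itemize}
\item[(i)] $B_{h^{1-\gamma}/C_0}(x)\subset S(x,h)\subset B_{C_0h^\gamma}(x)\Subset\Omega$.
\item[(ii)] If $S(z,h)$ meets $S(x,h)$, then $S(z,h)\subset S(x,Kh)$.
\item[(iii)] There is a symmetric matrix $M>0$ with $\det M=h^{n/2}$ such that
\[
\tilde u(\xi)=h^{-1}\big(u(x+M\xi)-u(x)-\nabla u(x)\cdot M\xi\big)
\]
satisfies $B_{1/K}\subset\{\tilde u<1\}$ and $\{\tilde u<t\}\subset B_{Kt^\gamma}$ for $0<t\le1$. On $\Sigma=\{\tilde u<1/2\}$,
\[
\|\tilde u\|_{C^{1,\gamma}(\Sigma)}+\|D^2\tilde u\|_{L^{1+\gamma}(\Sigma)}\le K .
\]
\end{itemize}
One choice of $U,h_0,C_0$ serves for all such potentials that are sufficiently close to $u$ locally uniformly.
\end{lemma}

By (i), the singular values of both $M$ and $hM^{-1}$ lie between constant multiples of $h^{1-\gamma}$ and $h^\gamma$.

Both regularity theorems end with the following form of the level set argument of \cite{Ca1,CP}. In it, $|\cdot|$ denotes outer measure.

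\begin{lemma}\label{cover}
Let $U\subset\R^n$ be bounded, $U'+B_{2d}\subset U$, $K\ge2$ and $A>0$. For $x\in U$ and $k\ge0$, let $a_k(x)>0$, and let $E_k(x)$ be open sets with $x\in E_{k+1}(x)\subset E_k(x)\subset B_{d2^{-k}}(x)$. Assume that for all $x$ and $k$:
\begin{itemize}
\item[(1)] $a_0(x)\le A$ and $a_{k+1}(x)\le Ka_k(x)$;
\item[(2)] $a_k(z)\ge a_k(x)/K$ for $z\in E_k(x)\cap U$;
\item[(3)] $\big|\{z\in U:\ E_k(z)\cap E_k(x)\ne\emptyset,\ \sup_{j\ge k}a_j(z)>Ka_k(x)\}\big|\le\varepsilon|E_k(x)|$.
\end{itemize}
If $\varepsilon K^{3p}\le1/2$, then every measurable $\psi$ with $|\psi|\le a^*:=\sup_ka_k$ satisfies $\int_{U'}|\psi|^p\le C(K,p)A^p|U|$.
\end{lemma}

\begin{proof}
For $i\ge0$ put $\lambda_i=AK^{3i}$ and $D_i=\{x\in U'+B_{2d2^{-i}}:a^*(x)>\lambda_i\}$. It suffices to prove that $|D_{i+1}|\le\varepsilon|D_i|$.

For $x\in D_{i+1}$, let $k(x)$ be the first index with $a_k(x)>K\lambda_i$. By (1), $k(x)>i$ and $a_{k(x)}(x)\le K^2\lambda_i$. By (2), $E_{k(x)}(x)\subset D_i$. Choose a maximal disjoint family $E_{k_l}(x_l)$, with $k_l=k(x_l)$, by treating the indices $k$ in increasing order. For each $x\in D_{i+1}$ there is then $l$ such that $k_l\le k(x)$ and $E_{k_l}(x)$ meets $E_{k_l}(x_l)$. Moreover,
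\[
\sup_{j\ge k_l}a_j(x)>\lambda_{i+1}\ge Ka_{k_l}(x_l).
\]
Hence (3) gives $|D_{i+1}|\le\varepsilon\sum_l|E_{k_l}(x_l)|\le\varepsilon|D_i|$.
\end{proof}

\section{$W^{2,p}$-regularity theory in all dimensions}\label{sec-all}

\subsection{Setup}
A \emph{rescaling} of $u$ at $x_0$, with height $h>0$, invertible matrix $M$ and dual center $y_0$, is a function
\[
\tilde u(\xi)=h^{-1}\big(u(x_0+M\xi)-y_0\cdot M\xi\big)+\text{const}.
\]
It forms a triple with $f(x_0+M\xi)$ and a constant multiple of $g(y_0+hM^{-T}\zeta)$. The quantity $\osc$ is unchanged by affine changes of variables and by multiplication of the density by a constant. No bounds on the densities are used until the proof of Theorem \ref{thm-all}(ii).

We call $u$ \emph{flat} in $B_R$ if $|u-q|\le\eta$ there. The constant $\eta=\eta(n)\le1/100$ is fixed in Lemma \ref{approx}. We write $\Delta^2_yu(x)=u(x+y)+u(x-y)-2u(x)$.

\subsection{Approximation estimates}

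\begin{lemma}\label{compact}
Let $(u_k,f_k,g_k)$ be triples and let $D\subset B_R$ be a ball. Assume that $\partial u_k(D)\subset B_R$, that $u_k\to w$ locally uniformly in $D$, and that $\osc(f_k,B_R)+\osc(g_k,B_R)\to0$. Then, along a subsequence, $\wei{f_k}_{B_R}/\wei{g_k}_{B_R}\to c\in[0,\infty)$, and $\det D^2w=c$ in $D$ in the Aleksandrov sense.
\end{lemma}

\begin{proof}
Let $c_k$ be the ratio of the averages. Divide the first identity of \eqref{mass} by $\wei{g_k}_{B_R}$. This gives
\[
\big||\partial u_k(E)|-c_k|E|\big|\le(1+c_k)\,o(1),
\]
uniformly over Borel sets $E\subset D$. The choice $E=D$ shows that $c_k$ is bounded. The conclusion follows from the weak continuity of Monge--Amp\`ere measures.
\end{proof}

\begin{lemma}\label{approx}
There is $\eta=\eta(n)\in(0,1/100]$ such that for every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $(u,f,g)$ be a triple with
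\begin{equation}\label{small}
u\text{ flat in }B_8,\qquad \osc(f,B_8)\le\delta,\qquad\osc(g,B_8)\le\delta .
\end{equation}
Then there is a smooth function $w$ on $B_5$, with $\det D^2w=c\in[1/2,2]$ constant, such that $|c-\wei f_{B_8}/\wei g_{B_8}|\le\varepsilon$ and, in $B_5$,
\[
|u-w|\le\varepsilon,\qquad |\nabla w-x|+|D^2w-I|\le\tfrac1{10},\qquad |D^3w|\le C(n).
\]
\end{lemma}

\begin{proof}
Flatness and convexity give $|y-x|\le2\sqrt\eta$ for $x\in B_7$ and $y\in\partial u(x)$. Suppose that the conclusion fails along a sequence with $\delta\to0$. By Lemma \ref{compact}, a subsequence converges in $B_7$ to a solution of $\det D^2w=c$ with $|w-q|\le\eta$. Computing $|\partial w(B_6)|$ shows that $c\in[1/2,2]$ if $\eta$ is small.

For $x_0\in B_5$, let $\ell$ be the tangent plane of $q$ at $x_0$. The set $\{w<\ell+1/8\}$ lies between $B_{1/4}(x_0)$ and $B_{3/4}(x_0)$. So Lemma \ref{pogorelov} gives $|D^3w|\le C(n)$ in $B_5$. By interpolation, $\|w-q\|_{C^2(B_5)}\le C(n)\eta^{1/3}$, and we fix $\eta$ accordingly. Then $w$ satisfies the conclusion for the late terms of the subsequence, a contradiction.
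\end{proof}

The next lemma adapts Caffarelli's contact set argument \cite{Ca1}. We touch $u$ from above, so that closeness of the densities in measure is enough.

\begin{lemma}\label{touch}
For every $\varepsilon>0$ there is $\delta>0$ such that \eqref{small} implies
\[
\Delta^2_yu(z)\le3|y|^2\quad\text{for all }|y|\le2,
\]
for all $z\in B_1$ outside a set of measure at most $\varepsilon$.
\end{lemma}

\begin{proof}
Take $w$ from Lemma \ref{approx}. Below, $o(1)$ refers to $\delta\to0$. Let $Z$ be the compact set of points $z$ which maximize
\[
u(z)-2w(z)+\nabla w(\xi)\cdot z\quad\text{over }\overline B_4
\]
for some $\xi\in\overline B_1$. Since $u-w=o(1)$ and $w$ is uniformly convex, $|z-\xi|=o(1)$. Thus $Z\subset B_{1+o(1)}$.

At $z\in Z$, the function $u$ is touched from above by $2w$ plus an affine function. This gives the stated bound for $z\in Z\cap B_1$. It also shows that $\nabla u$ exists and is Lipschitz on $Z$, that $2\nabla w(z)-\nabla u(z)=\nabla w(\xi)$, and that $0\le D^2u\le2D^2w$ a.e.\ in $Z$. The area formula and Minkowski's determinant inequality yield
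\begin{equation}\label{area}
c|B_1|=|\nabla w(B_1)|\le\int_Z\det(2D^2w-D^2u)\le\int_Z\big(2c^{1/n}-(\det D^2u)^{1/n}\big)^n .
\end{equation}

Let $F$ and $F^*$ be the subsets of $B_8$ where $|f/\wei f_{B_8}-1|>\sqrt\delta$ and $|g/\wei g_{B_8}-1|>\sqrt\delta$, respectively. Then $|F|\le C\sqrt\delta$ and $\int_{F^*}g\le C\sqrt\delta\,\wei g_{B_8}$. Since $\nabla u$ transports $f$ to $g$, the set of $x\in B_2\setminus F$ with $\nabla u(x)\in F^*$ has measure at most $C\sqrt\delta$. By \eqref{mass}, we conclude that $\det D^2u=c+o(1)$ in $B_2$ outside a set of measure $o(1)$. Now \eqref{area} gives $|Z|\ge|B_1|-o(1)$, and therefore $|B_1\setminus Z|=o(1)$.
\end{proof}

\subsection{Level set estimates}
Call an ellipsoid \emph{admissible} if it is contained in $B_{10}$ and its semi-axes lie in $[8r^2,8r]$ for some $r\in(0,1]$. In this subsection, $(u,f,g)$ is a triple such that
\begin{equation}\label{hyp}
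u\text{ is flat in }B_{10},\qquad \osc(f,E)\le\delta\ \text{ and }\ \osc(g,E)\le\delta\ \text{ for all admissible }E .
\end{equation}
The following iteration is modeled on \cite{DF2}.

\begin{lemma}\label{iterate}
There are $\rho\in(0,1/16]$ and $\delta_0>0$, depending only on $n$, with the following property. Assume \eqref{hyp} with $\delta\le\delta_0$. For $x\in B_2$ and $k\ge0$ there is a rescaling of $u$ at $x$ which satisfies \eqref{small}, and which is flat in $B_{10}$ if $k\ge1$. Its height is $\rho^{2k}$, its dual center lies in $B_{10}$, and its matrix is
\[
M_k(x)=\rho^kA_1\cdots A_k,\qquad |A_j|\le2,\quad |A_j^{-1}|\le2 .
\]
\end{lemma}

\begin{proof}
For $k=0$, take $M_0=I$ and dual center $x$. Given the $k$th rescaling $u_k$, take $w$ from Lemma \ref{approx}. Put $A=A_{k+1}=D^2w(0)^{-1/2}$ and
\[
u_{k+1}(\xi)=\rho^{-2}\big(u_k(\rho A\xi)-w(0)-\nabla w(0)\cdot\rho A\xi\big).
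\]
In $B_{10}$ we have $|u_{k+1}-q|\le\rho^{-2}\varepsilon+C(n)\rho$. We fix $\rho$, then $\varepsilon$, and then $\delta_0$, so that this is at most $\eta$.

The two changes of variables are $\xi\mapsto\rho A\xi$ and $\zeta\mapsto\nabla w(0)+\rho A^{-1}\zeta$. Both map $B_8$ into itself. In the original variables, the two images of $B_8$ therefore lie in $B_{10}$, and their semi-axes lie in $[8(\rho/2)^{k+1},8(2\rho)^{k+1}]$. As $(2\rho)^2\le\rho/2$, these images are admissible. Hence $u_{k+1}$ satisfies \eqref{small}.
\end{proof}

\begin{proposition}\label{local}
For each $p\in(1,\infty)$ there is $\delta=\delta(n,p)>0$ such that \eqref{hyp} implies $\|D^2u\|_{L^p(B_1)}\le C(n,p)$.
\end{proposition}

\begin{proof}
For $x\in B_2$, define
\[
|y|_{x,k}=|M_k(x)^{-1}y|,\qquad E_k(x)=\{z:|z-x|_{x,k}<1/4\},\qquad a_k(x)=\rho^{2k}|M_k(x)^{-1}|^2 .
\]
Then $|y|_{x,k}\le|y|_{x,k+1}\le2\rho^{-1}|y|_{x,k}$. Flatness gives
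\begin{equation}\label{second}
\big|\Delta^2_yu(\xi)-\rho^{2k}|y|_{x,k}^2\big|\le4\eta\rho^{2k}\qquad\text{if }|\xi-x|_{x,k}\le1\text{ and }|y|_{x,k}\le1 .
\end{equation}
We verify Lemma \ref{cover} with $U=B_2$, $U'=B_1$, $d=1/4$, $A=1$ and $K=6$. Condition (1) is clear.

Suppose that $\xi\in E_k(x)\cap E_k(z)$. Apply \eqref{second} for both $x$ and $z$, with vectors $y$ satisfying $\max\{|y|_{x,k},|y|_{z,k}\}=1$. The squares of the two norms of $y$ then differ by at most $8\eta$. So these norms are equivalent within a factor $2$. This proves (2), and it also shows that $|z-x|_{x,k}<1$.

Next apply Lemma \ref{touch} to the $k$th rescaling at $x$. For all $z$ with $|z-x|_{x,k}<1$, outside a set of measure $C\varepsilon|E_k(x)|$, it gives
\[
\Delta^2_yu(z)\le3\rho^{2k}|y|^2_{x,k}\le3a_k(x)|y|^2\quad\text{whenever }|y|_{x,k}\le2 .
\]
Let $z\in B_2$ be such a point with $E_k(z)\cap E_k(x)\neq\emptyset$, and let $j\ge k$. Choose $y$ with $|y|_{z,j}=1$ and $|y|^2=\rho^{2j}/a_j(z)$. Then $|y|_{x,k}\le2$, while \eqref{second} gives $\Delta^2_yu(z)\ge\rho^{2j}/2$. Hence $a_j(z)\le6a_k(x)$. This is (3), with $\varepsilon$ as small as we please.

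Finally, let $x\in B_1$ and $0<|y|\le1$. Let $j$ be the last index with $|y|_{x,j}\le1$, so that $|y|_{x,j}>\rho/2$. By \eqref{second},
\[
0\le\Delta^2_yu(x)\le2\rho^{2j}\le8\rho^{-2}a_j(x)|y|^2 .
\]
Lemma \ref{cover} now gives $\|\Delta^2_yu\|_{L^p(B_1)}\le C|y|^2$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-all}}
Let $\Omega_0$ be the set of points $x_0\in\Omega$ at which there is a sequence of rescalings with the following properties:
\begin{itemize}
\item they are flat in $B_{10}$, and their heights $h_k$ tend to zero;
\item their dual centers stay in a compact subset of $\Omega^*$;
\item for some $m\ge1$, all singular values of $M_k$ and $h_kM_k^{-T}$ lie in $[h_k^m,h_k^{1/m}]$ for large $k$.
\end{itemize}

Let $x_0\in\Omega_0$. In the original variables, an admissible ellipsoid of the $k$th rescaling has semi-axes in $[8r^2h_k^m,8rh_k^{1/m}]$. For large $k$ this interval lies in $[s^{m'},s]$, where $s=8rh_k^{1/m}$ and $m'=2m^2+2$. By Lemma \ref{ellipsoid}, the rescalings satisfy \eqref{hyp} with $\delta=\delta_k\to0$. Proposition \ref{local} then shows that, for every $p$, $u$ is of class $W^{2,p}$ near $x_0$. Also, if we fix a large $k$ with $\delta_k\le\delta_0$, then Lemma \ref{iterate} shows that $x_0+M_kB_2\subset\Omega_0$. Thus $\Omega_0$ is open, and $u\in W^{2,p}_{\rm loc}(\Omega_0)$ for all $p<\infty$.

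At almost every $x_0\in\Omega$, $u$ has a second order Taylor expansion and $\nabla u(x_0)\in\Omega^*$. By \eqref{mass}, also $D^2u(x_0)>0$ almost everywhere. The matrices $M=\sqrt h\,D^2u(x_0)^{-1/2}$ show that such points belong to $\Omega_0$. This proves (i).

For (ii), let $x_0\in\Omega$ be arbitrary, and consider the rescalings $\tilde u_h$ of Lemma \ref{sections}(iii). Along a sequence $h\to0$, they converge in $D=B_{1/(2K)}$ to a convex function $w\ge0$ with $w(0)=0$. For small $t$ we have $\{w<t\}\Subset D$. Lemmas \ref{ellipsoid} and \ref{compact} give $\det D^2w=c$. Since $w$ has a compact sublevel set with nonempty interior and is not constant on it, $c>0$. By Lemma \ref{pogorelov}, $w$ is smooth near $0$ and $D^2w(0)>0$.

Put $A=D^2w(0)^{-1/2}$. For a small fixed $t$, the function $t^{-2}w(tA\xi)$ is within $\eta/2$ of $q$ in $B_{10}$. Hence $t^{-2}\tilde u_h(tA\xi)$ is flat in $B_{10}$ for small $h$ along the sequence. The bounds on the singular values follow from Lemma \ref{sections}(i). So $x_0\in\Omega_0$. \qed

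\section{$W^{2,p}$-regularity theory in the plane}\label{sec-plane}

\subsection{Setup}
We now assume the hypotheses of Theorem \ref{thm-plane}. Unless stated otherwise, constants depend only on $\Lambda$.

Extend $f$ and $g$ by $1$, mollify them, restrict them to their domains, and restore equality of the masses by a constant factor. The new densities satisfy \eqref{bounds} with $2\Lambda$. On small balls meeting a given compact subset of the domain, their mean oscillation is at most $C\delta$. By the stability of optimal maps, a subsequence of their potentials converges locally uniformly to a potential for $f,g$. The gradients also converge locally uniformly in $\Omega$, since the limit is $C^1$ there.

It therefore suffices to prove a uniform estimate for smooth $f,g,u$, near an arbitrary point of $\Omega$. Take $U$ and $h_0$ from Lemma \ref{sections}. We decrease them, independently of the mollification, so that all the rectangles below lie in the regions where the mean oscillation is at most $C\delta$. Define
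\[
a(x,h)=h/b(x,h)^2,
\]
where $b(x,h)$ is the minimal width of $S(x,h)$. This number is comparable to $h|M^{-1}|^2$.

\subsection{Approximation estimates}
We compare \eqref{main} with a linear equation in which each coefficient depends on a single variable. The use of such comparison equations is familiar from \cite{KK}. The linearizing change of variables is the classical partial Legendre transform.

\begin{proposition}\label{planar}
There are $\theta\in(0,1/2)$, $\sigma>0$ and $C$ such that, if $\delta$ is small, then for $x\in U$ and $h\le h_0$,
\[
\int_{S(x,\theta h)}\big(\Delta u-Ca(x,h)\big)_+\le C\delta^\sigma a(x,h)\,|S(x,h)| .
\]
\end{proposition}

\begin{proof}
Rotate the source and the target together so that $M=\diag(m_1,m_2)$ with $m_1\ge m_2$. Let $\tilde u$ and $\Sigma$ be as in Lemma \ref{sections}(iii). Put $\tilde f(\xi)=f(x+M\xi)$ and $\tilde g(\zeta)=g(\nabla u(x)+hM^{-1}\zeta)$. Then $J:=\det D^2\tilde u=\tilde f/\tilde g(\nabla\tilde u)$. Since $\Delta u\le h|M^{-1}|^2\Delta\tilde u$, it is enough to prove that
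\begin{equation}\label{goal}
\int_{\{\tilde u<\theta\}}(\Delta\tilde u-C)_+\le C\delta^\sigma .
\end{equation}
The positive exponent $\sigma$ may decrease from line to line.

\emph{Step 1: reduction of each density to one variable.} The square $Q=[-K,K]^2$ contains $\Sigma$ and $\nabla\tilde u(\Sigma)$. Cover the rectangle $x+MQ$ by a single row of adjacent squares of side $2Km_2$, and replace $f$ by its average on each square. After rescaling and smoothing, we obtain a smooth function $\bar f(\xi_1)$ with $\int_Q|\tilde f-\bar f|\le C\delta$.

The dual rectangle $\nabla u(x)+hM^{-1}Q$ is short in the \emph{first} direction. The same construction therefore gives a smooth function $\bar g(\zeta_2)$ with $\int_Q|\tilde g-\bar g|\le C\delta$. Both $\bar f$ and $\bar g$ take values in $[(2\Lambda)^{-1},2\Lambda]$.

Let $\bar J=\bar f(\xi_1)/\bar g(\tilde u_2)$, where subscripts on functions denote derivatives. The map $\nabla\tilde u$ is injective, and its Jacobian is bounded below. Hence $\int_\Sigma|J-\bar J|\le C\delta$. H\"older's inequality and the $L^{1+\gamma}$ bound on $D^2\tilde u$ turn this into the weighted estimate
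\begin{equation}\label{weighted}
\int_\Sigma|J-\bar J|^2\,\Delta\tilde u\,d\xi\le C\delta^\sigma .
\end{equation}

\emph{Step 2: linearization.} The map $P(\xi)=(\xi_1,\tilde u_2(\xi))$ is a diffeomorphism of $\Sigma$ onto its image. If $|\xi_1|\le1/(4K)$, then $\tilde u(\xi_1,0)\le1/4$. So $\tilde u_2\ge1/(8K)$ at the upper end of the corresponding vertical chord of $\Sigma$, and $\tilde u_2\le-1/(8K)$ at its lower end. Consequently $\overline B_{4r}\subset P(\Sigma)$ for some $r=r(\Lambda)>0$. By Lemma \ref{sections}(iii), we can fix $\theta$ with $P(\{\tilde u<\theta\})\subset B_r$.

For $z=P(\xi)$, put $v(z)=z_2\xi_2-\tilde u(\xi)$. Then
\begin{equation}\label{legendre}
v_{22}=\frac1{\tilde u_{22}},\qquad v_{12}=-\frac{\tilde u_{12}}{\tilde u_{22}},\qquad v_{11}=-Jv_{22},\qquad d\xi=v_{22}\,dz .
\end{equation}
Let $L=\bar f(z_1)^{-1}\partial_{11}+\bar g(z_2)^{-1}\partial_{22}$, so that $Lv=(\bar J-J)v_{22}/\bar f$. We have $1/\tilde u_{22}\le\tilde u_{11}/J$ and $\tilde u_{12}^2\le\tilde u_{11}\tilde u_{22}$. Together with \eqref{weighted}, these inequalities give
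\[
\int_{B_{4r}}|D^2v|^2dz\le C\int_\Sigma\Delta\tilde u\,d\xi\le C,\qquad \int_{B_{4r}}|Lv|^2dz\le C\delta^\sigma .
\]

Solve $L\varphi=Lv$ in $B_{4r}$ with $\varphi=0$ on the boundary. We use the classical planar estimate of Bernstein and Talenti. On a disc, zero boundary values imply $\int\varphi_{11}\varphi_{22}\ge\int\varphi_{12}^2$. Integrating the identity
\[
\bar f\bar g\,(L\varphi)^2=\frac{\bar g}{\bar f}\varphi_{11}^2+\frac{\bar f}{\bar g}\varphi_{22}^2+2\varphi_{11}\varphi_{22},
\]
we obtain $\|D^2\varphi\|_{L^2(B_{4r})}\le C\delta^\sigma$.

\emph{Step 3: estimates for the comparison solution.} The function $V=v-\varphi$ is smooth and $LV=0$. Put
\[
X=V_{22}/\bar g=-V_{11}/\bar f,\qquad Y=V_{12}.
\]
As $\bar f$ depends only on $z_1$ and $\bar g$ only on $z_2$, we have $Y_1=-\bar fX_2$ and $Y_2=\bar gX_1$. Thus
\[
(\bar gX_1)_1+(\bar fX_2)_2=0,\qquad (Y_1/\bar f)_1+(Y_2/\bar g)_2=0 .
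\]
Both equations are uniformly elliptic and in divergence form. The De Giorgi--Moser estimates \cite[Chapter 8]{GT}, which do not depend on the smoothness of $\bar f,\bar g$, give $|X|+|Y|\le C$ in $B_{3r}$.

Since $v_{22}>0$, the negative part of $X$ is at most $C|D^2\varphi|$. The local bound for subsolutions then gives $X\ge-C\delta^\sigma$ in $B_{3r}$. On the other hand, \eqref{legendre} shows that
\[
\int_{B_r}\bar gX\,dz\ge|\{\tilde u<\theta\}|-C\delta^\sigma\ge c>0
\]
for small $\delta$. Harnack's inequality, applied to $X+C\delta^\sigma$, yields $X\ge c$ in $B_r$ for small $\delta$, with a new $c>0$.

It follows that $|D^2v|\le C$ and $v_{22}\ge c$ at every point of $B_r$ where $|D^2\varphi|$ is below a fixed small constant. At the corresponding points, \eqref{legendre} gives $|D^2\tilde u|\le C$. The remaining set $F\subset B_r$ satisfies $|F|\le C\delta^\sigma$. Hence
\[
|P^{-1}(F)|=\int_Fv_{22}\,dz\le C|F|^{1/2}\le C\delta^\sigma .
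\]
The $L^{1+\gamma}$ bound on $D^2\tilde u$ now implies \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-plane}}
We first note that
\begin{equation}\label{lower}
\fint_{S(x,h)}\Delta u\ge c\,a(x,h).
\end{equation}
Indeed, use the coordinates of the preceding proof. We have $\tilde u\le1/2$ in $B_{1/(2K)}$. So $\int\tilde u_{22}\,d\xi_2\ge c$ on every vertical chord of $\{\tilde u<1\}$ meeting this ball. Since $u_{22}=h|M^{-1}|^2\tilde u_{22}$, \eqref{lower} follows.

Fix $\tau\in(0,1)$ with $\tau^\gamma\le1/2$. For a small $h_1\le\theta h_0/K$, put
\[
s_k=\tau^kh_1,\qquad E_k(x)=S(x,s_k),\qquad a_k(x)=a(x,s_k).
\]
We verify Lemma \ref{cover} with a large constant $K_1=K_1(\Lambda)$ in place of $K$. We take $d=C_0h_1^\gamma$, and we let $U'$ be the ball concentric with $U$ of half the radius. Lemma \ref{sections}(i) gives the required inclusions, and a bound $a_0\le A$ that is independent of the mollification.

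Convexity gives $b(x,\tau h)\ge\tau b(x,h)$, which proves (1). If $z\in E_k(x)\cap U$, then $E_k(z)\subset S(x,Ks_k)$. Hence $b(z,s_k)\le Kb(x,s_k)$, which proves (2).

For (3), apply Proposition \ref{planar} with $h=Ks_k/\theta$. We have $a(x,h)\le Ca_k(x)$ and $|S(x,h)|\le C|E_k(x)|$. Therefore, for some $C_3=C_3(\Lambda)$, the function $\psi=(\Delta u-C_3a_k(x))_+$ satisfies
\begin{equation}\label{excess}
\int_{S(x,Ks_k)}\psi\le C\delta^\sigma a_k(x)|E_k(x)| .
\end{equation}
Suppose that $E_k(z)$ meets $E_k(x)$, and that $a_j(z)>K_1a_k(x)$ for some $j\ge k$. Then $E_j(z)\subset S(x,Ks_k)$. If $K_1$ is large, \eqref{lower} gives
\[
\int_{E_j(z)}\psi\ge a_k(x)|E_j(z)| .
\]
Select a maximal disjoint family of these sections, in order of decreasing height. By Lemma \ref{sections}(ii), the sections with the same centers and $K$ times the heights cover all such points $z$. By \eqref{excess}, these points form a set of measure at most $C\delta^\sigma|E_k(x)|$. Thus (3) holds with $\varepsilon=C\delta^\sigma$.

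We now choose $\delta=\delta(p,\Lambda)$ so that $\varepsilon K_1^{3p}\le1/2$. Since $u$ is smooth, $a(x,h)\to|D^2u(x)|/8$ as $h\to0$. Hence $|D^2u|\le8a^*$. Lemma \ref{cover} bounds $\|D^2u\|_{L^p(U')}$ independently of the mollification, and the theorem follows on passing to the limit. \qed

\appendix
\section{Proof of Lemma \ref{block}}

We start from a planar function whose Hessian becomes eccentric over many scales, in the spirit of \cite{Wa}. We then switch it off slowly in the third variable. All constants $C,c$ below are absolute.

\emph{Step 1: the planar function.} Fix $\zeta\in C_c^\infty(B_1)$ on $\R^2$ with $\zeta=1$ in $B_{1/2}$. Let $\Gamma=\diag(e^{-\kappa},e^\kappa)$ and $\beta(x)=\frac12\zeta(x)\wei{(\Gamma-I)x,x}$, so that $\|\beta\|_{C^3}\le C\kappa$. Define
\[
w(x)=q(x)+\sum_{j=0}^{N-1}4^{-2(N+j)}\beta\big(4^{N+j}\Gamma^{j/2}x\big).
\]
If $\kappa_0$ is small, the $j$th term is supported in a region where $q$ and the earlier terms add up to $\frac12\wei{\Gamma^jx,x}$. Hence $w$ is smooth and $D^2w>0$. Moreover, $w=q$ outside $B_{4^{-N}}$, and $w=\frac12\wei{\Gamma^Nx,x}$ in $B_{32^{-N}}$. The function $\phi=\log\det D^2w$ satisfies $|\phi|\le C\kappa\le1$ and $|\nabla\phi|\le e^{CN}$.

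\emph{Step 2: a path from $q$ to $w$.} For $s\in[0,1]$, let $w_s$ be the smooth convex solution of
\[
\det D^2w_s=e^{s\phi}\ \text{ in }B_1,\qquad w_s=q\ \text{ on }\partial B_1 .
\]
By uniqueness, $w_0=q$ and $w_1=w$. Where $D^2(w_s-w_{s'})\ge0$, Minkowski's inequality gives $\det^{1/2}D^2(w_s-w_{s'})\le e^{s\phi/2}-e^{s'\phi/2}$. The Aleksandrov--Bakelman--Pucci estimate therefore implies
\begin{equation}\label{stab}
\|w_s-w_{s'}\|_{L^\infty(B_1)}\le C\|e^{s\phi/2}-e^{s'\phi/2}\|_{L^2(B_1)}\le C4^{-N}|s-s'| .
\end{equation}

We use the following result of \cite{FJM}. If $\det D^2v=F$ in $B_1$, $v$ is convex and constant on $\partial B_1$, and $e^{-1}\le F\le e$, then $\|D^2v\|_{C^{1/2}(B_{3/4})}$ is bounded by a constant times a fixed power of $\|F\|_{C^{1/2}}$. (This is Caffarelli's $C^{2,1/2}$ estimate, applied in sections whose height is a suitable negative power of $\|F\|_{C^{1/2}}$.) It gives
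\begin{equation}\label{poly}
\|w_s\|_{C^{2,1/2}(B_{3/4})}\le e^{CN},\qquad D^2w_s\ge e^{-CN}I\quad\text{in }B_{3/4}.
\end{equation}
Interpolating between \eqref{stab} and \eqref{poly}, we get
\begin{equation}\label{holder-s}
\|w_s-w_{s'}\|_{C^2(B_{3/4})}\le e^{CN}|s-s'|^{1/5}.
\end{equation}
Outside $B_{4^{-N}}$ we have $\det D^2w_s=1$, and $|w_s-q|\le C4^{-N}$ by \eqref{stab}. Lemma \ref{pogorelov} and interpolation, used as in Lemma \ref{approx}, show that
\begin{equation}\label{annulus}
\|w_s-q\|_{C^2(B_{3/4}\setminus B_{1/2})}\le Ce^{-cN}.
\end{equation}

\emph{Step 3: smoothing the path.} Let $\pi(\tau)=\min\{\max\{\tau,0\},1\}$. Let $\bar w_\tau$ be the mollification of $\tau\mapsto w_{\pi(\tau)}$ at scale $e^{-m_1N}$. If the absolute constant $m_1$ is large, then \eqref{poly} and \eqref{holder-s} give
\[
(1-e^{-N})D^2w_{\pi(\tau)}\le D^2\bar w_\tau\le(1+e^{-N})D^2w_{\pi(\tau)}\quad\text{in }B_{3/4}.
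\]
Choose $\psi\in C_c^\infty(B_{3/4})$ equal to $1$ in $B_{1/2}$, and put $v_\tau=q+\psi(\bar w_\tau-q)$ on $\R^2$. Then $v_\tau=q$ for $\tau\le-1$, and $v_\tau=w$ for $\tau\ge2$. Using \eqref{annulus} where $\psi$ is not constant, we obtain
\[
D^2v_\tau\ge e^{-CN}I,\qquad |\log\det D^2v_\tau-\pi(\tau)\phi|\le Ce^{-cN}.
\]
In addition, $v_\tau-q$ and its first three derivatives in $\tau$ are bounded by $e^{CN}$ in $C^{2,1/2}(\R^2)$.

\emph{Step 4: the third variable.} Fix a smooth function $\Theta$ equal to $2$ on $(-\infty,0]$ and to $-1$ on $[1,\infty)$. For $R=e^{m_2N}$, define
\[
\tau(t)=\Theta\Big(\frac{\log(|t|/R)}{N}\Big),\qquad W(x)=v_{\tau(x_3)}(x')+\frac{x_3^2}2,\qquad\chi=\pi\circ\tau,
\]
with $\tau(0)=2$. The first three derivatives of $\tau$ are bounded by $C/R$. Hence $D^2W$ differs from the block matrix $\diag(D^2v_{\tau(x_3)},1)$ by at most $e^{CN}/R$. For a large absolute constant $m_2$, it follows that $D^2W\ge e^{-CN}I$ and
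\[
|\log\det D^2W-\chi(x_3)\phi(x')|\le Ce^{-cN}.
\]
The bounds of Step 3 also give $[\log\det D^2W]_{C^{1/2}}\le e^{CN}$.

The function $\chi$ is a fixed Lipschitz function of $N^{-1}\log(|t|/R)$. Since $\log|t|\in{\rm BMO}(\R)$, we have $\|\chi\|_{\rm BMO}\le C/N$. Finally, $W=q$ if $|x'|\ge1$ or $|x_3|\ge Re^N$, while $W=w(x')+x_3^2/2$ if $|x_3|\le R$. All assertions of the lemma follow with a large absolute constant $m$. \qed

\end{document}
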